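\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\gap}{gap}

\title{Periodic optimization for singular-hyperbolic systems and star flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An observable of a flow is {\em locked} if one and the same closed orbit carries the unique maximizing measure of every nearby observable. We prove that locked observables are open and dense, in the H\"older, Lipschitz and $C^1$ topologies, on every isolated sectional-hyperbolic set. This settles the topological form of the Hunt--Ott conjecture for the classical Lorenz attractor. The same conclusion holds for every star flow. Moreover, the star flows are exactly the flows for which it survives all small $C^1$ perturbations.
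\end{abstract}

\section{Introduction}

A {\em maximizing measure} of an observable $\varphi$ is an invariant probability measure giving $\varphi$ the largest possible mean. Hunt and Ott conjectured that, for chaotic systems and typical observables, this measure lies on a periodic orbit \cite{HO,YH}. Yang, Hunt and Ott \cite{YHO} extended the conjecture to flows such as the Lorenz system, where a singularity may replace the periodic orbit. Contreras \cite{C} proved the topological form of the conjecture for expanding maps and Lipschitz observables. His theorem was carried over to hyperbolic systems in \cite{HL1,HL2,MSV}, with the following outcome for flows.

\begin{prop}
\label{known}
Let $H$ be a hyperbolic attractor of a $C^2$ flow. Then a generic H\"older observable has a unique maximizing measure on $H$, and this measure lies on a periodic orbit.
\end{prop}

It is natural to ask what happens when the attractor contains a singularity. Morro, Sant'Anna and Varandas \cite{MSV} obtained partial results for geometric Lorenz attractors by approximating them with hyperbolic sets. The difficulty is to deal with maximizing measures whose support reaches the singularity. Recent progress concerns shift spaces beyond finite type \cite{HJXZ} and prevalence in place of genericity \cite{HKL}. To our knowledge the question has remained open for the Lorenz attractor. We answer it for all isolated sectional-hyperbolic sets and for all star flows, with no genericity or transitivity assumption on the flow.

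Here are the precise statements. Let $X$ be a $C^1$ vector field on a closed Riemannian manifold $M$, with flow $X_t$. A {\em closed orbit} is a periodic orbit or a singularity, and $\mu_O$ is the invariant probability measure on the closed orbit $O$. A compact invariant set $\Lambda$ is {\em isolated} if $\Lambda=\bigcap_{t\in\mathbb R}X_t(U)$ for some compact neighborhood $U$ of $\Lambda$. Attracting sets and $M$ itself are isolated. We denote by ${\cal M}(\Lambda)$ the set of invariant probability measures on $\Lambda$, and put
$$
\beta(\varphi)=\max_{\nu\in{\cal M}(\Lambda)}\int\varphi\,d\nu .
$$
The measures attaining this maximum are the {\em maximizing measures} of $\varphi$. By a {\em space of observables} ${\cal E}$ we mean $C^1(M)$ or one of the H\"older spaces $C^{0,\alpha}(M)$, $0<\alpha\leq1$.

\begin{defi}
An observable $\varphi\in{\cal E}$ is {\em locked} if there is a closed orbit $O\subset\Lambda$ such that $\mu_O$ is the only maximizing measure of every observable in some neighborhood of $\varphi$ in ${\cal E}$.
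\end{defi}

Locked observables form an open set by definition, so the issue is their density.

The set $\Lambda$ is {\em sectional-hyperbolic} if its singularities are hyperbolic and there are a continuous invariant splitting $T_\Lambda M=E^s\oplus E^c$, with $E^s\neq0$ and $\dim E^c\geq2$, and constants $C,\lambda>0$ such that, for $x\in\Lambda$ and $t\geq0$:
\begin{enumerate}
\item $\|DX_t|E^s_x\|\leq Ce^{-\lambda t}$;
\item $\|DX_t|E^s_x\|\cdot\|DX_{-t}|E^c_{X_t(x)}\|\leq Ce^{-\lambda t}$;
\item $|\det(DX_{-t}|V)|\leq Ce^{-\lambda t}$ for every two-dimensional subspace $V\subset E^c_x$.
\end{enumerate}
In dimension three this is the singular-hyperbolicity of \cite{MPP}.

\begin{maintheorem}
\label{thA}
Let $\Lambda$ be an isolated sectional-hyperbolic set of a $C^1$ vector field. Then the locked observables are open and dense in every space of observables.
\end{maintheorem}

The attractor of the Lorenz equations with parameters $10,28,8/3$ is singular-hyperbolic \cite{T,MPP}. Hence we obtain the following.

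\begin{clly}
On the classical Lorenz attractor, an open and dense set of H\"older, Lipschitz or $C^1$ observables have a unique maximizing measure. It lies on a periodic orbit or at the origin, and it is locally independent of the observable.
\end{clly}

Recall that $X$ generates a {\em star flow} if all closed orbits of all vector fields $C^1$ close to $X$ are hyperbolic. The next result identifies the flows for which the conjecture holds robustly. In it we take $\Lambda=M$.

\begin{maintheorem}
\label{thB}
The following are equivalent for a $C^1$ vector field $X$.
\begin{enumerate}
\item $X$ generates a star flow.
\item For every vector field $C^1$ close to $X$, the locked observables are dense in every space of observables.
\item For every vector field $C^1$ close to $X$, the locked observables are dense in $C^1(M)$.
\end{enumerate}
\end{maintheorem}

Behind these results is an alternative which holds for every observable, typical or not.

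\begin{maintheorem}
\label{thC}
Let $\Lambda$ be an isolated sectional-hyperbolic set and let $\varphi$ be H\"older. Then either
\begin{itemize}
\item the Dirac mass at some singularity is maximizing, or
\item all maximizing measures lie on one hyperbolic set without singularities, and
$$
\sup_{x\in\Lambda,\ t\geq0}\ \int_0^t\big(\varphi(X_\tau(x))-\beta(\varphi)\big)\,d\tau<\infty .
$$
\end{itemize}
\end{maintheorem}

Some comments are in order. The known proofs of Proposition \ref{known} rest on shadowing, which fails for chain transitive singular-hyperbolic sets with a singularity \cite{WW}. Density of periodic measures is not a substitute, as an example in \cite{HJXZ} shows. Thus an argument specific to singularities is needed.

The outline of the proofs resembles an argument of Morales and Pacifico \cite{MP}. They consider the limit set of an unstable branch of the singularity in a non-transitive singular-hyperbolic set. First they show that this limit set misses the singularity, so that it is hyperbolic. Then they follow a central interval along the branch and find many times at which it has uniform size. Two of these intervals return close to each other, and a periodic orbit placed between them contradicts non-transitivity, unless the limit set is itself periodic.

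We consider the support of a maximizing measure, with maximality in the role of non-transitivity. Suppose that $\beta(\varphi)=0$ and that $\varphi<0$ at the singularities. Along an orbit segment we discard the intervals on which the integral of $\varphi$ decreases at a definite rate. At the remaining times the orbit is far from the singularities and is uniformly hyperbolic in both directions of time. If the integral over the segment were large, two of these times would produce a periodic orbit of positive mean. So the integrals are bounded above, and therefore bounded below on the support of a maximizing measure. This support then misses the singularities and is hyperbolic (Theorem \ref{main3}). In Section 4 we use close returns to this hyperbolic set to find a periodic orbit that can be locked. Section 5 contains the proof of Theorem \ref{thB}.

Several ingredients are borrowed. The closing lemma in Section 2 is a version of Liao's, with the weights of \cite{G}. Orbit segments near singularities are also discarded in the study of equilibrium states \cite{PYY}. The passage from upper to lower bounds is as in \cite{Mo}. The hyperbolic part of Section 4 adapts \cite{BQ,C,HL1,HL2,ST}. We prove it in full because our hyperbolic set need not be isolated. Our method gives no information on $C^r$ observables for $r>1$.

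\section{Preliminary results}

In what follows $\Lambda$ is an isolated set with neighborhood $U$ as above, and $\Sing$ is the set of zeros of $X$. We fix $\alpha$, taking $\alpha=1$ if ${\cal E}=C^1(M)$. We write $\|g\|_\alpha=\|g\|_\infty+[g]_\alpha$, where $[g]_\alpha$ is the H\"older constant, and
$$
S_Ig(x)=\int_Ig(X_\tau(x))\,d\tau,\qquad S_tg=S_{[0,t]}g .
$$
The letter $C$ denotes a constant which may change from line to line. An ergodic measure is {\em regular} if it is not the Dirac mass at a singularity.

For $x\notin\Sing$ let $N_x=X(x)^\perp$. The linear Poincar\'e flow $P_t:N_x\to N_{X_t(x)}$ is $DX_t$ followed by the orthogonal projection. Its scaled version is
$$
P^*_t=\frac{|X(x)|}{|X(X_t(x))|}\,P_t .
$$
Fix $L\geq1$ such that $e^{L|t|}$ bounds $\|DX_t\|$, $\|P_t\|$ and $\|P_t^*\|$. For every invariant set $Z$ one has
\begin{equation}
\label{dist}
d(X_t(x),Z)\leq e^{L|t|}d(x,Z).
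\end{equation}

Let $\Gamma$ be a compact invariant set. An invariant splitting $N=N^s\oplus N^u$ over $\Gamma\setminus\Sing$, with constant dimensions, is {\em $(T_0,\eta)$-dominated} if
$$
\|P_t|N^s_x\|\cdot\|P_{-t}|N^u_{X_t(x)}\|\leq e^{-\eta t}\qquad(t\geq T_0).
$$
The same inequality then holds for $P^*$. It is standard that such a splitting is continuous, is determined by $\dim N^s$, passes to limits at regular points, and has angles bounded away from zero. Define
$$
a^s(x)=\frac1{T_0}\log\|P^*_{T_0}|N^s_x\|,\qquad
a^u(x)=\frac1{T_0}\log\|P^*_{-T_0}|N^u_x\|,
$$
and put $a^s=a^u=L$ on $\Gamma\cap\Sing$. These functions are bounded and upper semicontinuous on $\Gamma$, and continuous off $\Sing$. Cutting $[0,t]$ into blocks of length $T_0$ and averaging over the position of the first cut, we get a constant $C_0$ such that
\begin{equation}
\label{subadd}
\log\|P^*_t|N^s_x\|\leq S_ta^s(x)+C_0,\qquad
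\log\|P^*_{-t}|N^u_{X_t(x)}\|\leq S_ta^u(x)+C_0
\end{equation}
for $t\geq0$. The bounded function $\log(|X\circ X_{T_0}|/|X|)$ has zero mean for every regular ergodic measure, by the theorems of Birkhoff and Poincar\'e. So the means of $a^s$ and $a^u$ for such a measure can be computed with $P$ instead of $P^*$.

\begin{defi}
The set $\Lambda$ has {\em property (H)} if its singularities are hyperbolic and there are $T_0,\eta>0$ such that every regular ergodic $\mu\in{\cal M}(\Lambda)$ has a $(T_0,\eta)$-dominated splitting over $\supp\mu\setminus\Sing$ with
$$
\int a^s\,d\mu\leq-\eta,\qquad\int a^u\,d\mu\leq-\eta .
$$
We call $\dim N^s$ the {\em index} of $\mu$. Conditions involving a zero bundle are void.
\end{defi}

\begin{lemma}
\label{H}
Sectional-hyperbolic sets have property (H), with a single splitting over $\Lambda\setminus\Sing$. If $X$ generates a star flow, then $M$ has property (H).
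\end{lemma}

\begin{proof}
Let $\Lambda$ be sectional-hyperbolic. The $E^s$-component of $X$ is invariant and bounded along negative orbits, so it vanishes. Let $N^s$ be the orthogonal projection of $E^s$ to $N$, and let $N^u=E^c\cap N$. Then
$$
\|P_t|N^s\|\leq C\|DX_t|E^s\|,\qquad\|P_{-t}|N^u\|\leq\|DX_{-t}|E^c\|,
$$
which gives domination. Condition (3), applied to planes containing $X(x)$, gives
$$
\|P_{-t}|N^u_x\|\leq Ce^{-\lambda t}\,|X(x)|/|X(X_{-t}(x))| .
$$
Property (H) follows for $T_0$ large.

For star flows we repeat the argument of \cite[Theorem 5.6]{SGW}. By Liao's theorem (\cite{L}, see \cite[Lemma 2.1]{SGW}) there are $T_0,\eta$ with the following property. For every $Y$ close to $X$ and every periodic orbit $O$ of $Y$ of period at least $T_0$, the hyperbolic splitting of $O$ is $(T_0,\eta)$-dominated, and $\log\|P_{T_0}|N^s\|$ and $\log\|P_{-T_0}|N^u\|$ have $\mu_O$-mean at most $-\eta T_0$. By the ergodic closing lemma \cite{W}, a regular ergodic measure $\mu$ which is not periodic is a limit of measures $\mu_{O_n}$, where $O_n$ is a periodic orbit of $Y_n$ and $Y_n\to X$. The periods tend to infinity, and we may assume that the index is constant. The splittings converge to a dominated splitting over $\supp\mu\setminus\Sing$. The two inequalities pass to the limit, since the integrands are uniformly bounded and $\mu(\Sing)=0$.

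It remains to consider the periodic orbits of $X$ of period less than $T_0$. They are finite in number because all closed orbits are hyperbolic. They are covered by replacing $T_0$ with a multiple and decreasing $\eta$.
\end{proof}

We may always assume that $N^s$ and $N^u$ are both non-zero. Indeed, multiply $M$ by two circles, one with a very strong sink and the other with a very strong source, and place $\Lambda$ over these two points. The new set is isolated and has property (H). Restricting observables to $M$ transfers the density of locked observables back to the original flow.

Next we recall Liao's scaled sections (see \cite[Section 2]{GY}). For $x\notin\Sing$ and $v\in N_x$ put $e_x(v)=\exp_x(|X(x)|v)$. Fix $T\geq1$. There is $r_0>0$ such that, for all regular $x$, all $t\in[T,2T]$ and $y=X_t(x)$, the flow defines a $C^1$ {\em holonomy} $F$ on $\{v\in N_x:|v|\leq r_0\}$ by
$$
X_{t(v)}(e_x(v))=e_y(F(v)),\qquad|t(v)-t|\leq C|v|.
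$$
One has $F(0)=0$ and $DF(0)=P_t^*$, and $DF(v)\to DF(0)$ as $v\to0$, uniformly in $x$ and $t$. If $y$ stays in a compact set without singularities, we may also take $y$ at a small distance $d$ from $X_t(x)$. Then $|F(0)|\leq Cd$, $|t(v)-t|\leq C(|v|+d)$, and $F$ is $C^1$ close to the previous holonomy. In both cases
\begin{equation}
\label{step}
|S_{t(v)}g(e_x(v))-S_tg(x)|\leq C\|g\|_\alpha(|v|+d)^\alpha .
\end{equation}

A {\em cycle} in $\Gamma$ is a sequence $(x_j,t_j)$, $j\in\mathbb Z/n\mathbb Z$, with $x_j\in\Gamma\setminus\Sing$ and $t_j\in[T,2T]$. Its {\em jumps} are the numbers $d_j=d(X_{t_j}(x_j),x_{j+1})$. Note that any orbit segment of length at least $T$ can be divided into pieces with lengths in $[T,2T]$.

\begin{lemma}
\label{closing}
Let $\Gamma$ have a dominated splitting. Fix $T$, a compact set $Q\subset\Gamma\setminus\Sing$ and $\bar c\geq1$. There are $\delta,C>0$ with the following property. Let $(x_j,t_j)$ be a cycle with jumps at most $\delta$. Suppose that there are weights $0<c_j\leq\bar c$ such that
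\begin{equation}
\label{weights}
\|P^*_{t_j}|N^s_{x_j}\|\leq\frac{c_{j+1}}{2c_j},\qquad
\|P^*_{-t_j}|N^u_{X_{t_j}(x_j)}\|\leq\frac{c_j}{2c_{j+1}},
\end{equation}
and that $x_{j+1}\in Q$ and $c_{j+1}=1$ whenever $d_j\neq0$. Then there are a periodic point $p$ and $\pi>0$, with $X_\pi(p)=p$, such that the orbit of $p$ stays within $C\max d_j$ of $\Gamma$ and
$$
\Big|S_\pi g(p)-\sum_jS_{t_j}g(x_j)\Big|\leq C\|g\|_\alpha\sum_jd_j^\alpha
\qquad\text{for all }g\in C^{0,\alpha}(M).
$$
\end{lemma}

\begin{proof}
Give $N_{x_j}$ the norm $|v|_j=\max(|v^s|,|v^u|)/c_j$. By (\ref{weights}) the ratios $c_{j+1}/c_j$ are bounded away from $0$ and $\infty$. Write the holonomy from $N_{x_j}$ to $N_{x_{j+1}}$ as
$$
F_j(v)=A_jv+w_j+R_j(v),\qquad w_j=F_j(0).
$$
Here $A_j=P^*_{t_j}$ if $d_j=0$. Otherwise $A_j$ is $P^*_{t_j}$ followed by an isomorphism close to the identity which matches the splittings. Given $\epsilon>0$, take $r$ and $\delta$ small. In the new norms, $A_j|N^s$ and $A_j^{-1}|N^u$ then have norm at most $2/3$, we have $|w_j|_{j+1}\leq Cd_j$, and $R_j$ is $\epsilon$-Lipschitz on $\{|v|_j\leq r\}$.

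Extend the indices periodically to $\mathbb Z$. For a periodic sequence $z_j\in N_{x_{j+1}}$, the periodic solution of $v_{j+1}=A_jv_j+z_j$ is
$$
v_j=\sum_{i<j}A_{j-1}\cdots A_{i+1}z_i^s-\sum_{i\geq j}A_j^{-1}\cdots A_i^{-1}z_i^u,
$$
so that $|v_j|_j\leq\sum_i(2/3)^{|i+1-j|}|z_i|_{i+1}$. Substitute $z_j=w_j+R_j(v_j)$. For $\epsilon$ and $\delta$ small, the contraction principle gives a periodic solution of $v_{j+1}=F_j(v_j)$ with $\max|v_j|_j\leq C\max d_j$. Raising the estimate for $|v_j|_j$ to the power $\alpha$ and summing over a period, we obtain
$$
\sum_j|v_j|_j^\alpha\leq C\sum_jd_j^\alpha+C\epsilon^\alpha\sum_j|v_j|_j^\alpha .
$$
The last term is absorbed if $\epsilon$ is small. Since $|v_j|\leq2\bar c|v_j|_j$, the lemma follows from (\ref{step}) with $p=e_{x_0}(v_0)$.
\end{proof}

Taking $g=1$ we see that $|\pi-\sum t_j|\leq C\sum d_j^\alpha$. If $\Gamma\subset\Lambda$ and $\delta$ is small, the orbit of $p$ lies in $U$ and hence in $\Lambda$.

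Let now $K$ be a hyperbolic set without singularities. Choose $T$ so that $\|P_t^*|N^s\|$ and $\|P^*_{-t}|N^u\|$ are at most $1/2$ on $K$ for $t\geq T$. Then Lemma \ref{closing} applies, with $c_j=1$, to every cycle in $K$ with small jumps. We also have the following estimate.

\begin{lemma}
\label{follow}
There are $r,C>0$ and $\theta<1$ with the following property. Let $x\in K$ and let $F_j$ be the holonomy between the sections at $X_{jT}(x)$ and $X_{(j+1)T}(x)$. If $v_0,\dots,v_n$ have norm at most $r$ and $v_{j+1}=F_j(v_j)$, then
$$
|v_j|\leq C(\theta^j|v_0|+\theta^{n-j}|v_n|).
$$
\end{lemma}

\begin{proof}
Use the norm $\max(|v^s|,|v^u|)$ and take $r$ small. If $v_j$ lies in the cone $\{|v^u|\geq|v^s|\}$, then so does $v_{j+1}$, and $|v_{j+1}|\geq\frac32|v_j|$. If $v_{j+1}$ is not in this cone, then $|v_{j+1}|\leq\frac23|v_j|$.
\end{proof}

The last lemma of this section will be used three times. For a closed orbit $O$ put $d_O=d(\cdot,O)$.

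\begin{lemma}
\label{excursion}
Let $O$ be a closed orbit and let $g$ be a continuous function on a compact invariant set $\Gamma$. Let $\gamma>0$ and $0<\rho<e^{-L}\rho'$. Suppose that the following hold on $\Gamma$.
\begin{enumerate}
\item[(a)] $g<0$ where $d_O\geq\rho$, and $g\leq-\gamma$ where $e^{-L}\rho'\leq d_O\leq\rho'$.
\item[(b)] The integral of $g$ is at most $\gamma$ over every orbit segment in $\{d_O<\rho'\}$ with both ends in $\{d_O\leq\rho\}$.
\end{enumerate}
Then $\int g\,d\nu<0$ for every ergodic $\nu\in{\cal M}(\Gamma)$ whose support is not contained in $\{d_O\leq\rho'\}$.
\end{lemma}

\begin{proof}
Take a $\nu$-typical point $x$ with $d_O(x)>\rho'$. Its orbit visits $\{d_O>\rho'\}$ with positive frequency, and $g$ is bounded above there by a negative constant. So it suffices to prove $S_Jg(x)\leq0$ for each component $J=(a,b)$ of $\{t>0:d_O(X_t(x))<\rho'\}$. This is clear if $d_O>\rho$ along $J$. Otherwise let $a'$ and $b'$ be the first and the last time in $J$ at which $d_O\leq\rho$. By (\ref{dist}) one has $d_O\geq e^{-L}\rho'$ during $[b-1,b]$, and so $b'<b-1$. The interval $[a',b']$ contributes at most $\gamma$, the interval $[b-1,b]$ at most $-\gamma$, and the rest of $J$ at most $0$.
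\end{proof}

\section{Non-singular maximizing measures}

In this section we show that maximizing measures keep away from the singularities, in a way that is stable under changes of the observable.

\begin{thm}
\label{main3}
Let $\Gamma\subset\Lambda$ be a compact invariant set with a $(T_0,\eta)$-dominated splitting over $\Gamma\setminus\Sing$. Let $\varphi\in C^{0,\alpha}(M)$ satisfy $\beta(\varphi)=0$ and the two conditions below.
\begin{enumerate}
\item $\varphi<0$ on $\Gamma\cap\Sing$.
\item $\int a^s\,d\nu\leq-\eta$ and $\int a^u\,d\nu\leq-\eta$ for every maximizing measure $\nu$ of $\varphi$ supported in $\Gamma$.
\end{enumerate}
Then $S_t\varphi$ is bounded above on $\Gamma$, uniformly in $t\geq0$. Moreover, there is a hyperbolic set $K\subset\Gamma$ without singularities with the following property. For every neighborhood $W$ of $K$ and every $\varphi'$ close enough to $\varphi$ in $C^{0,\alpha}(M)$, each maximizing measure of $\varphi'$ supported in $\Gamma$ is supported in $W$.
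\end{thm}

We need some preliminary lemmas. The first one says that an orbit segment can lose hyperbolicity only by paying for it in the integral of $\varphi$.

\begin{lemma}
\label{pay}
There are $A,s,c>0$ such that $As\leq\eta/6$, $\varphi<-3s$ on $\Gamma\cap\Sing$, and, for all $x\in\Gamma$, all intervals $I$ and $b\in\{a^s,a^u\}$,
\begin{align}
S_I\varphi(x)&\leq\tfrac s2|I|+c,\label{sublinear}\\
S_Ib(x)&\leq-\tfrac\eta2|I|-A\,S_I\varphi(x)+c.\label{price}
\end{align}
\end{lemma}

\begin{proof}
Let $g$ be bounded and upper semicontinuous on $\Gamma$, with negative mean for every measure in ${\cal M}(\Gamma)$. Then $S_Ig$ is uniformly bounded above. Otherwise there would be arbitrarily long segments with positive integral, and a limit of their empirical measures would give $g$ a non-negative mean.

The set of $\nu\in{\cal M}(\Gamma)$ with $\int b\,d\nu\geq-\eta/2$ is compact, and $\int\varphi\,d\nu<0$ on it by condition (2). Since $\int\varphi\,d\nu\leq0$ for all $\nu$, the function $b+\eta/2+A\varphi$ has only negative means when $A$ is large. Now choose $s$ small, and apply the previous paragraph to these two functions and to $\varphi-s/2$.
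\end{proof}

From now on $\varphi'$ is any observable with $\beta(\varphi')=0$ and $\|\varphi'-\varphi\|_\alpha\leq s/2$. Every observable close to $\varphi$ is of this form after subtraction of a small constant. All constants below are independent of $\varphi'$. By (\ref{sublinear}),
\begin{equation}
\label{sublinear2}
S_I\varphi'(x)\leq s|I|+c .
\end{equation}

\begin{defi}
Fix $x\in\Gamma$ and $\ell>0$. A closed interval $I\subset[0,\ell]$ is {\em deficient} if $S_I\varphi'(x)<-s|I|-c$. A time in $[0,\ell]$ is {\em free} if it belongs to no deficient interval.
\end{defi}

Deficient intervals remain deficient when slightly enlarged. Hence the set of free times is closed.

\begin{lemma}
\label{free}
There are $c_1,\ell_0>0$ and a compact set $Q\subset\Gamma\setminus\Sing$ such that the following hold whenever $\ell\geq\ell_0$.
\begin{enumerate}
\item If $J$ is a component of the set of non-free times, then $S_J\varphi'(x)\leq c$.
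\item If $I\subset[0,\ell]$ is a closed interval containing a free time, then $S_Ib(x)\leq-\frac\eta4|I|+c_1$ for $b\in\{a^s,a^u\}$.
\item If $t$ is free, then $X_t(x)\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $J$ is exhausted by intervals $J'$ which are finite unions of deficient intervals. Take a minimal cover of $J'$ by deficient intervals contained in it, ordered from left to right. Those in odd position are pairwise disjoint, and so are those in even position. Hence there are disjoint deficient intervals $I_1,\dots,I_m\subset J'$ of total length at least $|J'|/2$. Their complement in $J'$ consists of at most $m+1$ intervals, to which we apply (\ref{sublinear2}). We get
$$
S_{J'}\varphi'(x)\leq\big(-\tfrac s2|J'|-mc\big)+\big(\tfrac s2|J'|+(m+1)c\big)=c .
$$

In (2) the interval $I$ is not deficient, so $S_I\varphi(x)\geq-\frac32s|I|-c$. The claim follows from (\ref{price}) and $As\leq\eta/6$.

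For (3), put $t_*=c/s+1$ and $\ell_0=2t_*$. We have $\varphi'<-2s$ on a fixed neighborhood of $\Gamma\cap\Sing$. Choose $Q$ so that every point of $\Gamma\setminus Q$ stays in this neighborhood for all times in $[-t_*,t_*]$. If $X_t(x)\notin Q$, then any interval of length $t_*$ in $[0,\ell]$ containing $t$ is deficient.
\end{proof}

\begin{lemma}
\label{return}
There are $\delta,H>0$ such that, if $\ell\geq\ell_0$ and $t\leq t'$ are free times with $d(X_t(x),X_{t'}(x))\leq\delta$, then $S_{[t,t']}\varphi'(x)\leq H$.
\end{lemma}

\begin{proof}
Fix $T\geq\max(T_0,1)$ with $\eta T/4\geq C_0+2$. In particular $e^{-\eta T}\leq1/4$. We may assume that $t'-t\geq2T(c_1+1)$, for otherwise the bound is trivial. Divide the segment from $X_t(x)$ to $X_{t'}(x)$ into $n\geq c_1$ pieces with initial points $x_j$ and lengths $t_j\in[T,2T]$, $0\leq j<n$. This is a cycle whose only jump ends at $x_0\in Q$. Put
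$$
\sigma_j=\log\big(2\|P^*_{t_j}|N^s_{x_j}\|\big),\qquad
\upsilon_j=-\log\big(2\|P^*_{-t_j}|N^u_{X_{t_j}(x_j)}\|\big).
$$
Domination gives $\sigma_j\leq\upsilon_j$. By (\ref{subadd}) and Lemma \ref{free}(2), applied to intervals starting at $t$ or ending at $t'$,
$$
\sum_{i<j}\sigma_i\leq c_1-j,\qquad-\sum_{i\geq j}\upsilon_i\leq c_1-(n-j).
$$
Define
$$
\log c_j'=\max\Big(\sum_{i<j}\sigma_i,\ -\sum_{i\geq j}\upsilon_i\Big),\qquad0\leq j\leq n .
$$
Then $c'_0=c'_n=1$ and $c'_j\leq e^{c_1}$. The increments of the two sequences inside the maximum are $\sigma_j$ and $\upsilon_j$. Hence $\sigma_j\leq\log(c'_{j+1}/c'_j)\leq\upsilon_j$, which is (\ref{weights}) for the weights $c'_j$.

For $\delta$ small, Lemma \ref{closing} gives a periodic orbit in $\Lambda$. The integral of $\varphi'$ over it is at most $0$ because $\beta(\varphi')=0$. Therefore $S_{[t,t']}\varphi'(x)\leq C\|\varphi'\|_\alpha\delta^\alpha$.
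\end{proof}

\begin{prop}
\label{bounded}
There is $B$ such that $S_\ell\varphi'(x)\leq B$ for all $x\in\Gamma$, all $\ell\geq0$ and all $\varphi'$ as above.
\end{prop}

\begin{proof}
We may assume that $\ell\geq\ell_0$. Cover $Q$ by closed sets $Q_1,\dots,Q_k$ of diameter at most $\delta$. Let $t$ be either $0$ or a free time. If there is no free time after $t$, then $S_{[t,\ell]}\varphi'(x)\leq c$ by Lemma \ref{free}(1). Otherwise the same lemma, or continuity, gives a free time $t'>t$ with $S_{[t,t']}\varphi'(x)\leq c+1$. Choose $Q_i$ containing $X_{t'}(x)$, and let $t''$ be the last free time at which the orbit is in $Q_i$. By Lemma \ref{return},
$$
S_{[t,t'']}\varphi'(x)\leq H+c+1 .
$$
Start from $t=0$ and repeat this step with $t''$ in place of $t$. No set $Q_i$ is used twice. Hence $S_\ell\varphi'(x)\leq k(H+c+1)+c$.
\end{proof}

{\flushleft{\bf Proof of Theorem \ref{main3}: }}
The first assertion is Proposition \ref{bounded}. Let $\nu\in{\cal M}(\Gamma)$ be a maximizing measure of $\varphi'$, and put $u=\sup_{t\geq0}S_t\varphi'$ on $\Gamma$. Then $0\leq u\leq B$ and $u\geq S_t\varphi'+u\circ X_t$. Both sides of the last inequality have the same $\nu$-mean, so they agree almost everywhere. It follows by continuity that
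\begin{equation}
\label{lower}
S_I\varphi'(x)\geq-B\qquad\text{for all }x\in\supp\nu\text{ and all intervals }I.
\end{equation}
Define
$$
K=\{x\in\Gamma:\ S_I\varphi(x)\geq-B\text{ for all intervals }I\}.
$$
This set is compact and invariant, and it contains no singularity by condition (1). By (\ref{price}) and (\ref{subadd}), $P^*$ uniformly contracts $N^s$ in the future and $N^u$ in the past over $K$. On $K$ the cocycles $P$ and $P^*$ differ by a bounded factor. Thus the linear Poincar\'e flow is hyperbolic over $K$, and so $K$ is a hyperbolic set \cite{D}.

Finally, let $\varphi'_n\to\varphi$, and let $x_n$ belong to the support of a maximizing measure of $\varphi'_n$ in ${\cal M}(\Gamma)$. By (\ref{lower}) every limit point of $(x_n)$ lies in $K$. This proves the last assertion.
\qed

{\flushleft{\bf Proof of Theorem \ref{thC}: }}
Subtract a constant so that $\beta(\varphi)=0$, and suppose that no Dirac mass at a singularity is maximizing. Almost every ergodic component of a maximizing measure is maximizing, hence regular. By Lemma \ref{H}, Theorem \ref{main3} applies with $\Gamma=\Lambda$. Take $\varphi'=\varphi$ in its conclusion.
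\qed

\section{Proof of Theorem \ref{thA}}

Theorem \ref{thA} is an immediate consequence of Lemma \ref{H} and the result below.

\begin{thm}
\label{main4}
If an isolated set $\Lambda$ has property (H), then the locked observables are dense in every space of observables.
\end{thm}

We begin with the case of a maximizing singularity.

\begin{lemma}
\label{singular}
Let $\sigma\in\Lambda$ be a hyperbolic singularity with $\varphi(\sigma)=\beta(\varphi)$. Let $\chi\geq0$ be a $C^1$ function vanishing only at $\sigma$. Then $\varphi-\epsilon\chi$ is locked for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Take $\rho'$ so small that $\sigma$ is the only full orbit in the closed $\rho'$-ball about $\sigma$, and that every orbit segment $X_{[0,t]}(x)$ in this ball satisfies
$$
d(X_\tau(x),\sigma)\leq C(e^{-\lambda\tau}+e^{-\lambda(t-\tau)})
$$
for some fixed $\lambda>0$. Put $\rho=e^{-L}\rho'/2$ and $\gamma=\frac\epsilon2\min\{\chi(x):d(x,\sigma)\geq\rho\}$. For $h\in{\cal E}$ let $g=h-h(\sigma)-\epsilon\chi$. The integral of $g$ over any segment in the ball is at most $C[h]_\alpha$. So Lemma \ref{excursion} applies when $\|h\|_\alpha$ is small, and $\int g\,d\nu<0$ for every ergodic $\nu\neq\mu_\sigma$. Adding $\int\varphi\,d\nu\leq\varphi(\sigma)$, we see that $\mu_\sigma$ is the only maximizing measure of $\varphi-\epsilon\chi+h$.
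\end{proof}

Next we treat the hyperbolic case. Let $\varphi\in C^{0,\alpha}(M)$ satisfy $\beta(\varphi)=0$. Suppose that $\varphi$ has a maximizing measure $\mu$ whose support $Z$ lies in a hyperbolic set $K\subset\Lambda$ without singularities. Fix a compact neighborhood $W\subset U$ of $K$, free of singularities, whose maximal invariant set $K_1$ is hyperbolic. Then $K_1\subset\Lambda$. Let $T$ and $\delta$ be given for $K_1$ by Lemma \ref{closing} and the remarks after it.

\begin{prop}
\label{lock}
For every $\epsilon\in(0,1)$ there are a periodic orbit $O\subset K_1$ and $\tau>0$ with the following property. If $\|h\|_\infty\leq\tau$ and $[h]_\alpha\leq1$, then the mean of $\varphi-\epsilon d_O^\alpha+h$ is maximized in ${\cal M}(K_1)$ only by $\mu_O$.
\end{prop}

The proof requires three lemmas.

\begin{lemma}
\label{mane}
There is an $\alpha$-H\"older function $f\leq0$ on $K_1$ which has the same mean as $\varphi$ for every measure in ${\cal M}(K_1)$. Moreover, $f\geq-C\,d(\cdot,Z)^\alpha$.
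\end{lemma}

\begin{proof}
Given $R>0$, define the {\em value} of a chain $y_0,\dots,y_n$ in $K_1$, $n\geq1$, by
$$
\sum_{j<n}\big(S_T\varphi(y_j)-R\,d(X_T(y_j),y_{j+1})^\alpha\big).
$$
We claim that the values are bounded above if $R$ is large. By Lemma \ref{closing} and $\beta(\varphi)=0$, there is $R_0$ such that, for $R=R_0$, every chain with $y_n=y_0$ and jumps at most $\delta$ has value at most $0$. Hence a chain with jumps at most $\delta/2$ and $d(y_n,y_0)\leq\delta/2$ has value at most $R_0\delta^\alpha$.

Cover $K_1$ by $k$ sets of diameter at most $\delta/2$. By passing each time to the last visit to the current set, we split any chain with jumps at most $\delta/2$ into at most $k$ chains of the previous kind and at most $k$ single steps. So for all $R\geq R_0$ its value is at most $B_1=k(R_0\delta^\alpha+T\|\varphi\|_\infty)$. Now take $R\geq R_0$ with $R(\delta/2)^\alpha\geq B_1+T\|\varphi\|_\infty$. A step with a jump larger than $\delta/2$ has value at most $-B_1$. Cutting at such steps, we see that every chain has value at most $B_1$. This proves the claim.

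Let $u(y)$ be the supremum of the values of the chains ending at $y$. Changing the last point of a chain gives $[u]_\alpha\leq R$. Appending the point $X_T(y)$ gives $u(X_T(y))\geq u(y)+S_T\varphi(y)$. So $f=(S_T\varphi+u-u\circ X_T)/T$ has the first properties. Since $\int f\,d\mu=0$, the function $f$ vanishes on $Z$, and the last inequality follows.
\end{proof}

Fix $\tau_0\in(0,1)$ so small that all periods in $K_1$ exceed $3\tau_0$ and that, for some $C_1$,
\begin{equation}
\label{straight}
|v|\leq C_1\,d(e_x(v),X_t(x))\qquad(x\in K_1,\ |t|\leq\tau_0,\ v\in N_x\text{ small}).
\end{equation}
For a periodic orbit $O\subset K_1$ of minimal period $\pi$, define
$$
\gap(O)=\min\{d(p,X_t(p)):p\in O,\ \tau_0\leq t\leq\pi-\tau_0\}.
$$
For any periodic orbit $O$ of minimal period $\pi$ and any $p\in O$, define
$$
\dev(O)=\int_0^\pi d(X_t(p),Z)^\alpha\,dt .
$$

\begin{lemma}
\label{bq}
For all $\kappa,\zeta>0$ there is a periodic orbit $O$, of period $\pi$, such that $\max(\pi,1)^\kappa\dev(O)\leq\zeta$.
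\end{lemma}

\begin{proof}
This is the counting argument of \cite{BQ}. Take a finite partition of $Z$ into sets of small diameter. Let $n(m)$ be the number of words of length $m$ which occur as itineraries of $X_T|Z$. By submultiplicativity there is $h_0\geq0$ with $n(m)\geq e^{h_0m}$ and $n(m)=e^{h_0m+o(m)}$.

Consider the graph whose vertices are these words, with an arrow $w\to w'$ when $ww'$ occurs. Suppose that it has no circuit of length at most $q$. Then a path with $q$ vertices has distinct vertices. It is also determined by its set of vertices, since a second ordering would contain an arrow going backwards along the first, and this would close a short circuit. Therefore
$$
e^{h_0qm}\leq n(qm)\leq\binom{n(m)}q\leq\Big(\frac{e\,n(m)}q\Big)^q,
$$
that is, $q\leq e\,n(m)e^{-h_0m}$. So there is a circuit $w_1,\dots,w_q$ with $q=e^{o(m)}$.

Let $m$ be even and choose $x_i\in Z$ with itinerary $w_iw_{i+1}$. The points $X_{mT}(x_i)$ and $x_{i+1}$ have the same itinerary for $m$ steps. So the orbit of the first crosses the successive sections along the orbit of the second, at small vectors. By Lemma \ref{follow} there is $s_i\in[-1,1]$ such that
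$$
d\big(X_{3mT/2+s_i}(x_i),\,X_{mT/2}(x_{i+1})\big)\leq C\theta^{m/2}.
$$
The segments of length $mT+s_i$ starting at $X_{mT/2}(x_i)$ thus form a cycle in $Z$ with at most $q$ non-zero jumps. Apply Lemma \ref{closing} with $g=1$ and with $g=d(\cdot,Z)^\alpha$. We obtain a periodic orbit with $\pi\leq Cqm$ and $\dev(O)\leq Cq\theta^{\alpha m/2}$. Now let $m\to\infty$.
\end{proof}

\begin{lemma}
\label{gap}
For every $\xi>0$ there is a periodic orbit $O\subset K_1$ with $\dev(O)\leq\xi\gap(O)^\alpha$.
\end{lemma}

\begin{proof}
We may assume that $Z$ contains no periodic orbit. Then there is $\delta_1\in(0,\delta)$ such that the $\delta_1$-neighborhood of $Z$ lies in $W$, and $d(x,X_t(x))>\delta_1$ for all $x$ in this neighborhood and all $t\in[\tau_0,T+3]$. Periods are bounded below, so (\ref{dist}) shows that $d(\cdot,Z)^\alpha\leq C\dev(O)$ on $O$. Hence, if $\zeta$ is small, every periodic orbit with $\dev(O)\leq\zeta$ lies in this neighborhood, and so in $K_1$.

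Suppose that such an orbit does not satisfy the lemma. Then $\gap(O)^\alpha<\dev(O)/\xi\leq\zeta/\xi$, so $\gap(O)<\delta_1$ if $\zeta$ is small. Take $p\in O$ and $t\in[\tau_0,\pi/2]$ with $d(p,X_t(p))=\gap(O)$. Necessarily $t>T+3$, and so $\pi>6$. Closing the segment $X_{[0,t]}(p)$ by Lemma \ref{closing}, we get a periodic orbit $O'$ whose period $\pi'$ and deviation satisfy
$$
\pi'\leq\frac\pi2+C\gap(O)^\alpha\leq\frac{2\pi}3,\qquad
\dev(O')\leq\dev(O)+C\gap(O)^\alpha\leq\Big(1+\frac C\xi\Big)\dev(O).
$$
This step can be repeated at most $\log_{3/2}\pi$ times. In that many steps the deviation is multiplied by at most $\pi^\kappa$, where $\kappa=\log_{3/2}(1+C/\xi)$. Start with the orbit given by Lemma \ref{bq}. Then the deviation never exceeds $\zeta$, so the process can only stop at an orbit satisfying the lemma.
\end{proof}

{\flushleft{\bf Proof of Proposition \ref{lock}: }}
Let $O$ be given by Lemma \ref{gap} for a small $\xi$ to be chosen. Let $\pi$ be its period and $G=\gap(O)$. The constants below do not depend on $\epsilon$, $\xi$, $O$ or $h$. Put $\tau=\xi G^\alpha/\pi$ and
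$$
g=f-\epsilon d_O^\alpha+h-\int(f+h)\,d\mu_O .
$$
Then $\int g\,d\mu_O=0$ and $\|g\|_\alpha\leq C$. We must prove that $\int g\,d\nu<0$ for every other ergodic $\nu\in{\cal M}(K_1)$. Lemma \ref{mane} gives $\int f\,d\mu_O\geq-C\dev(O)/\pi$. Hence, for some constant $C_2$,
$$
g\leq\omega-\epsilon d_O^\alpha,\qquad\text{where }\omega=C_2\xi G^\alpha/\pi .
$$
Put $\rho'=\kappa_0G$, where $\kappa_0$ is a small constant. Define $\rho$ by $\epsilon\rho^\alpha=2\omega$, and let $\gamma=\frac\epsilon2(e^{-L}\rho')^\alpha$. If $\xi$ is small compared with $\epsilon$, then $\rho<e^{-L}\rho'$ and condition (a) of Lemma \ref{excursion} holds.

Consider a segment $X_{[0,t]}(x)\subset K_1$ along which $d_O\leq\rho'$. Let $p\in O$ be a point closest to $x$, so that $x=e_p(v_0)$ with $v_0\in N_p$. Put $p_j=X_{jT}(p)$, $v_{j+1}=F_j(v_j)$ and $y_j=e_{p_j}(v_j)$. We claim that
\begin{equation}
\label{tube}
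|v_j|\leq C_1d_O(y_j)
\end{equation}
as long as the crossings $y_j$ belong to the segment. This holds for $j=0$ by (\ref{straight}). If it holds for $j$, then $|v_{j+1}|\leq C\rho'$. So the point of $O$ closest to $y_{j+1}$ is within $C\rho'<G$ of $p_{j+1}$. By the definition of the gap it has the form $X_{t'}(p_{j+1})$ with $|t'|<\tau_0$, and (\ref{straight}) proves the claim. In particular, by Lemma \ref{follow}, $O$ is the only full orbit of $K_1$ in $\{d_O\leq\rho'\}$.

Suppose now that both ends of the segment lie in $\{d_O\leq\rho\}$, and let $y_n$ be the last crossing. It occurs less than $2T$ before the end. Hence $|v_0|,|v_n|\leq C\rho$ by (\ref{tube}) and (\ref{dist}), and Lemma \ref{follow} gives $\sum_j|v_j|^\alpha\leq C\rho^\alpha$. Since $g\leq\omega$ and $g$ has zero mean on $O$, we have $S_{nT}g(p)\leq\omega\pi$. Using (\ref{step}) we conclude that
$$
S_tg(x)\leq\omega\pi+C\rho^\alpha+2T\omega\leq C\xi G^\alpha/\epsilon .
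$$
This is at most $\gamma$ if $\xi$ is small compared with $\epsilon^2$. So condition (b) holds too, and Lemma \ref{excursion} finishes the proof.
\qed

{\flushleft{\bf Proof of Theorem \ref{main4}: }}
Observables with a unique maximizing measure are dense in ${\cal E}$. Indeed, given $\varphi_0\in{\cal E}$, the function $h\mapsto\beta(\varphi_0+h)$ is convex and continuous on the separable space $C^1(M)$. By Mazur's theorem it is G\^ateaux differentiable on a dense set. At a point of differentiability all maximizing measures agree on $C^1(M)$, and so they coincide.

Thus it suffices to approximate an observable $\varphi$ which has a unique maximizing measure $\mu$ and satisfies $\beta(\varphi)=0$. The measure $\mu$ is ergodic. If it is the Dirac mass at a singularity, we apply Lemma \ref{singular}. So assume that $\mu$ is regular, of index $i$.

Let $\Gamma_j$ be the closure of the union of the supports of the regular ergodic measures of index $j$ in ${\cal M}(\Lambda)$. By property (H) there is a $(T_0,\eta)$-dominated splitting with $\dim N^s=j$ over $\Gamma_j\setminus\Sing$. Suppose that $\mu$ is a limit of regular ergodic measures of index $j$. Then $\supp\mu\subset\Gamma_j$. The functions $a^s,a^u$ of $\Gamma_j$ are bounded and continuous $\mu$-almost everywhere, so their $\mu$-means are at most $-\eta$. By (\ref{subadd}), $j$ is the number of negative Lyapunov exponents of $P^*$ for $\mu$. Hence $j=i$.

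As $\varphi'\to\varphi$, the maximizing measures of $\varphi'$ converge to $\mu$. So, for $\varphi'$ close to $\varphi$, the ergodic ones are regular of index $i$, and all of them are supported in $\Gamma_i$. Theorem \ref{main3} applies to $\varphi$ and $\Gamma=\Gamma_i$, because $\mu$ is the only maximizing measure. It gives a hyperbolic set $K\supset\supp\mu$. Choose $W$ and $K_1$ as before Proposition \ref{lock}. Then there is a neighborhood ${\cal V}$ of $\varphi$ in $C^{0,\alpha}(M)$ such that all maximizing measures of all observables in ${\cal V}$ belong to ${\cal M}(K_1)$.

Take $\epsilon<1/4$ small, and let $O$ and $\tau$ be given by Proposition \ref{lock}. If ${\cal E}=C^{0,\alpha}(M)$, then $\varphi-\epsilon d_O^\alpha$ is within $C\epsilon$ of $\varphi$, and so lies in the interior of ${\cal V}$. It is locked by Proposition \ref{lock}.

If ${\cal E}=C^1(M)$, smooth $d_O$ to a $C^1$ function $k$ with $\|k-d_O\|_\infty<\tau/2$ and Lipschitz constant at most $2$. Then $\varphi-\epsilon k$ is within $C\epsilon$ of $\varphi$ in $C^1(M)$. For $h'$ small in $C^1(M)$ we have
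$$
\varphi-\epsilon k+h'=\varphi-\epsilon d_O+h,\qquad h=\epsilon(d_O-k)+h',
$$
with $\|h\|_\infty\leq\tau$ and $[h]_1\leq1$. Hence $\varphi-\epsilon k$ is locked.
\qed

\section{Proof of Theorem \ref{thB}}

Star flows form an open set. So (1) implies (2) by Lemma \ref{H} and Theorem \ref{main4}, and (2) obviously implies (3). That (3) implies (1) is the content of the following result.

\begin{thm}
If $X$ does not generate a star flow, then there are vector fields arbitrarily $C^1$ close to $X$ for which some non-empty open subset of $C^1(M)$ contains no locked observable.
\end{thm}

\begin{proof}
After a small perturbation, $X$ has a non-hyperbolic closed orbit $O$. We use Franks' lemma in the form of \cite[Lemmas 1.1 and 1.3]{MSS}. By a further small perturbation, the vector field near $O$ (if $O$ is a singularity) or the Poincar\'e map near $O$ (if $O$ is periodic) can be made equal, in a chart, to any linear map close to its derivative. We choose this linear map so that its neutral spectrum consists of one simple real eigenvalue or one simple conjugate pair. In the periodic case we also take the neutral eigenvalues to be roots of unity. We keep the name $X$ for the new vector field.

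Write the coordinates of the chart as $z=z^s+z^c+z^u$, and let $E^0\neq0$ be the neutral subspace. Every small $z\in E^0$ lies on a closed orbit $O_z$, and $X_{\pi(z)}(z)=z$ for some positive $C^1$ function $\pi$ on a neighborhood of $0$ in $E^0$. Fix $\rho'$ so small that the linear description holds on a neighborhood of $\{d_O\leq\rho'\}$. Every full orbit in this set is one of the orbits $O_z$.

Let $\chi\geq0$ be a $C^1$ function vanishing exactly on $O$. Consider $\varphi=-\chi+h$ with $\|h\|_{C^1}\leq1$, and put $g=\varphi-\beta(\varphi)$. Since $|\beta(\varphi)|\leq\|h\|_\infty$, we have $g\leq-\chi+2\|h\|_\infty$. We apply Lemma \ref{excursion} with
$$
\gamma=\tfrac12\min\{\chi(x):e^{-L}\rho'\leq d_O(x)\leq\rho'\}.
$$
Take an orbit segment in $\{d_O<\rho'\}$ with ends in $\{d_O\leq\rho\}$. In the periodic case consider its successive crossings of the section; the initial and final pieces contribute at most $C\|h\|_\infty$ to the integral of $g$. The components $z^s$ and $z^u$ are at most $C\rho$, and they decay exponentially with the distance from the first and the last end respectively. So the integral of $g$ differs by at most $C\rho$ from its integral over a segment of the closed orbit $O_{z^c}$. The latter is at most $C\|h\|_\infty$, because $g$ has non-positive mean on $O_{z^c}$, the periods are bounded, and $g\leq2\|h\|_\infty$. Thus the integral over the original segment is at most $C\rho+C\|h\|_\infty$.

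Choose first $\rho$ and then $\|h\|_{C^1}$ small. Conditions (a) and (b) then hold. It follows that, for all $\varphi$ in a $C^1$ neighborhood of $-\chi$, every ergodic maximizing measure is $\mu_{O_z}$ for some $z\in E^0$.

Suppose that such a $\varphi$ is locked, with closed orbit $O_z$. The function $d_{O_z}$ is a uniform limit of functions $k$ which are bounded in $C^1(M)$. There is $c>0$ such that $\mu_{O_z}$ maximizes $\varphi+ck$ for all of them. Passing to the limit, we get
\begin{equation}
\label{corner}
\int\varphi\,d\mu_{O_z}-\int\varphi\,d\nu\geq c\int d_{O_z}\,d\nu\qquad\text{for all }\nu\in{\cal M}(M).
\end{equation}
On the other hand, the function
$$
w\in E^0\longmapsto\int\varphi\,d\mu_{O_w}=\frac{S_{\pi(w)}\varphi(w)}{\pi(w)}
$$
is $C^1$ and has a local maximum at $z$. So the left side of (\ref{corner}) is $o(|w-z|)$ for $\nu=\mu_{O_w}$. Let $w$ tend to $z$ along a line of $E^0$ containing $0$ and $z$. Then $d(w,O_z)\geq|w-z|/C$. By (\ref{dist}) and the bound on the periods, the right side of (\ref{corner}) is at least $|w-z|/C$. This is a contradiction.
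\end{proof}

\end{document}
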